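\documentclass[reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\ba}{\mathbf a}
\newcommand{\ep}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Rm}{\mathrm{Rm}}
\DeclareMathOperator{\sech}{sech}

\title{Classification of rotationally symmetric ancient compact solutions to the Yamabe flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify all rotationally symmetric ancient solutions to the Yamabe flow on $S^n$, $n\ge3$, with no assumption on their curvature, energy or type. They are in one-to-one correspondence with the finite and infinite sequences of pairs of positive numbers. Sequences of length $k$ give the solutions that converge, as $t\to-\infty$, to a tower of $k$ spheres. Infinite sequences give the solutions of unbounded energy, and each of these is a limit of towers. The proof is a nonlinear version of the classical theory of moments, based on counting the intersections of two solutions.
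\end{abstract}

\section{Introduction}

The Yamabe flow
\begin{equation}\label{eq-YF}
\frac{\partial g}{\partial t}=-R\,g
\end{equation}
deforms a metric inside its conformal class with speed given by the scalar curvature $R$. It was proposed by Hamilton, and its forward behavior on compact manifolds was worked out by Chow \cite{Ch}, Ye \cite{Y}, Schwetlick and Struwe \cite{SS} and Brendle \cite{B1,B2}. On $S^n$, $n\ge3$, every solution conformal to the round metric shrinks to a round point in finite time \cite{Y,PS}. This article concerns the past of such solutions.

\begin{defn}
A solution of \eqref{eq-YF} is \emph{ancient} if it is defined for all sufficiently negative times. It is of \emph{type I} if $|t|\max|\Rm|(\cdot,t)$ stays bounded as $t\to-\infty$, and of \emph{type II} otherwise.
\end{defn}

The following ancient solutions on $S^n$ are known.

\smallskip\noindent{\bf Contracting spheres and King solutions.} These are explicit and of type I. The solutions of King \cite{K} look in the far past like a long cylinder closed by two caps.

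\smallskip\noindent{\bf Merging traveling waves.} Daskalopoulos, del Pino, King and Sesum \cite{DDKS1,DDKS2} found a five parameter family of type I solutions, formed by two shrinking solitons facing each other. See also Hsu \cite{Hs}.

\smallskip\noindent{\bf A tower of two bubbles.} Daskalopoulos, del Pino and Sesum \cite{DDS} used parabolic gluing to construct a type II solution which looks like two spheres joined by a thin neck. They announced that their method extends to more spheres.

\smallskip\noindent{\bf Solutions without rotational symmetry.} Chen, Kim and Musso \cite{CKM} constructed solutions whose bubbles concentrate at the vertices of regular polygons.

\medskip
For the Ricci flow on $S^2$, the spheres and the King--Rosenau solutions are the only ancient solutions \cite{DHS}. The authors of \cite{DDS} took their example as evidence that no classification might be possible for $n\ge3$. We show that there is one in the rotationally symmetric class, which contains the first three items above. Towers of bubbles turn out to generate all solutions in this class.

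\medskip
We use cylindrical coordinates. Write
$$g=u^{\frac4{n-2}}\,(dy^2+g_{S^{n-1}}),\qquad u=u(x,t),\qquad x=\tfrac{n-2}2\,y.$$
After $t$ is multiplied by a dimensional constant, \eqref{eq-YF} becomes
\begin{equation}\label{eq-u}
(u^p)_t=u_{xx}-u,\qquad p=\frac{n+2}{n-2}.
\end{equation}
For $t<0$ we also use the rescaled variables
$$u(x,t)=(\kappa|t|)^{\frac1{p-1}}\,U(x,\tau),\qquad \tau=-\kappa^{-1}\log|t|,\qquad \kappa=\frac{p-1}p,$$
and we always denote the rescaled solution by the corresponding capital letter. It satisfies
\begin{equation}\label{eq-U}
(U^p)_\tau=U_{xx}-U+U^p .
\end{equation}
The positive steady states of \eqref{eq-U} in $H^1(\R)$ are the translates of the \emph{bubble}
$$w(x)=\Big(\tfrac{p+1}2\,\sech^2\tfrac{(p-1)x}2\Big)^{\frac1{p-1}},$$
which represents a round sphere. Note that $w(0)>1$. The King solutions are given by
\begin{equation}\label{eq-king}
U^{1-p}=\alpha(\tau)+\beta(\tau)\cosh((p-1)x),\qquad \alpha\to1,\quad 0<\beta\to0\quad\text{as }\tau\to-\infty;
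\end{equation}
see \cite[Section 2]{DDKS2}.

We regard functions of $x$ as functions on $S^n$ minus its poles $x=\pm\infty$. The metric $g$ is smooth on $S^n$ when $u/w$ extends to a smooth positive function. In that case the conformal factor at the two poles is recorded by the \emph{pole values}
$$u_\pm(t)=\lim_{x\to\pm\infty}e^{|x|}u(x,t),\qquad \Pi u(t)=(u_-(t),u_+(t))\in\R^2_+:=(0,\infty)^2 .$$
We say that $u$ and $v$ \emph{match at time $t$} if $\Pi u(t)=\Pi v(t)$.

Let $\cA$ be the set of solutions of \eqref{eq-u} for which $u/w$ is smooth and positive on $S^n\times(-\infty,0]$. We give it the topology of smooth convergence of $u/w$ on compact sets. After a translation in time, every rotationally symmetric ancient solution on $S^n$ belongs to $\cA$.

\begin{defn}\label{def-tower}
A solution $u\in\cA$ is a \emph{tower of $k$ bubbles} if there are continuous functions $\xi_1(\tau)<\dots<\xi_k(\tau)$ such that, as $\tau\to-\infty$,
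$$\xi_{j+1}-\xi_j\to\infty,\qquad \sup_{x\in\R}\Big|U(x,\tau)-\sum_{j=1}^kw(x-\xi_j(\tau))\Big|\to0 .$$
The set of these solutions is denoted by $\cT_k$. We put $\cT_0=\{0\}$ and $\Pi 0=(0,0)$.
\end{defn}

Our first result says that a bubble can be added to any tower, with two free parameters, and that no ancient solution has more freedom than this.

\begin{theorem}\label{thm-add}
Let $n\ge3$, $k\ge1$, $0=t_1>\dots>t_k$ and $v\in\cT_{k-1}$.
\begin{itemize}
\item[(i)] For each $a\in\R^2_+$ there is exactly one $v'\in\cT_k$ which matches $v$ at $t_1,\dots,t_{k-1}$ and satisfies $\Pi v'(t_k)=\Pi v(t_k)+a$.
\item[(ii)] If $u\in\cA$ matches $v$ at $t_1,\dots,t_{k-1}$ and $u\ne v$, then $\Pi u(t_k)-\Pi v(t_k)\in\R^2_+$.
\end{itemize}
\end{theorem}

Fix once and for all distinct times $s_1=0,s_2,s_3,\dots$ which are dense in $(-\infty,0]$ and satisfy $s_j>-j$. Let $\ba=(a_1,a_2,\dots)$ be a nonempty sequence in $\R^2_+$, finite or infinite. Starting from $v_0=0$, Theorem \ref{thm-add} defines $v_k\in\cT_k$ by
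\begin{equation}\label{eq-rec}
\Pi v_k(s_j)=\Pi v_{k-1}(s_j)\quad(j<k),\qquad \Pi v_k(1-k)=\Pi v_{k-1}(1-k)+a_k .
\end{equation}
The \emph{energy} of a solution is its Yamabe quotient. Up to a constant factor it equals
$$Y(u)=\frac{\int_\R(u_x^2+u^2)\,dx}{\big(\int_\R u^{p+1}dx\big)^{2/(p+1)}}.$$
Our main result is the following.

\begin{theorem}\label{thm-main}
Let $n\ge3$. If $\ba$ is infinite, the towers $v_k$ converge in $\cA$ to a solution $u_\ba$. If $\ba$ has length $k$, put $u_\ba=v_k$. Then:
\begin{itemize}
\item[(i)] Every $u\in\cA$ equals $u_\ba$ for exactly one sequence $\ba$.
\item[(ii)] The map $\ba\mapsto u_\ba$ is a homeomorphism of $(\R^2_+)^k$ onto $\cT_k$ for each $k$, and of $(\R^2_+)^{\mathbb N}$ onto $\cA\setminus\bigcup_k\cT_k$.
\item[(iii)] The energy of $u_\ba$ is bounded as $t\to-\infty$ if and only if $\ba$ is finite.
\item[(iv)] At $t=0$ we have $v_2\le v_4\le\dots\le u_\ba\le\dots\le v_3\le v_1$.
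\end{itemize}
\end{theorem}

In particular, the King solutions and the solutions of \cite{DDKS1,DDKS2} are limits of towers. In Section \ref{sec-prop} we also show that the solution of \cite{DDS} is the only even tower of two bubbles, up to scaling and translation in time, and that the curvature of a generic ancient solution exceeds any prescribed rate of growth along a sequence of times tending to $-\infty$.

\begin{remark}
The parameters $a_k$ are read off at finite times, and not from an expansion at $t=-\infty$. This allows us to treat solutions of unbounded energy without describing their backward limits. Rotational symmetry is essential to the proof, and the solutions of \cite{CKM} are not covered.
\end{remark}

Theorem \ref{thm-main} has an analogue for the Fisher--KPP equation. Hamel and Nadirashvili \cite{HN} conjectured that its entire solutions are limits of superpositions of traveling fronts, and Guo, Wang and Zhou \cite{GWZ} recently proved this. Those results concern solutions lying between two constant states, and they use the linearization at the unstable one. The corresponding condition for \eqref{eq-U} is $U\le1$, which every tower violates. The finite energy part of our theorem may be compared with the classification of finite entropy curve shortening flows in \cite{CSSZ}.

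Our model is the theory of moments of Chebyshev, Markov and Krein \cite{KS}. There, $2k$ moments of a positive measure are reproduced by a measure with $k$ atoms, which is extremal for the next moment. Here pole values play the role of moments and bubbles play the role of atoms. Linearity is replaced by the Sturm theory of parabolic equations \cite{M,A,CP}, whose use on invariant manifolds goes back at least to \cite{BF}.

\medskip
The main steps of the proof are these.
\begin{itemize}
\item In Section \ref{sec-diff} we show that two solutions lose two intersections each time they match.
\item In Section \ref{sec-ivp} we prove a version of Theorem \ref{thm-add} on a finite interval $[-T,0]$. Towers are replaced by solutions whose initial value is a sum of $k$ Green functions. The energy of these solutions is bounded independently of $T$.
\item In Section \ref{sec-towers} we let $T\to\infty$ and find that towers are dense in $\cA$. We then prove that a tower of $k$ bubbles rises above any other ancient solution at most $k$ times.
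\item In Section \ref{sec-add} we use this count to prevent bubbles from escaping to the poles, which gives Theorem \ref{thm-add}. The proof of Theorem \ref{thm-main} is completed at the end of Section \ref{sec-prop}.
\end{itemize}

\section{The set up of the problem}

\subsection{Compact solutions}

Throughout, $I$ denotes $[-T,0]$ or $(-\infty,0]$, and inequalities between pairs hold in each component.

\begin{defn}
A \emph{compact solution on $I$} is a solution $u$ of \eqref{eq-u} such that $u/w$ is positive and continuous on $S^n\times I$, and smooth for $t>\inf I$. It is \emph{monotone} if it is nonincreasing in $t$.
\end{defn}

We use the following standard facts.

\begin{itemize}
\item[(F1)] Each positive continuous rotationally symmetric function on $S^n$ is the initial value of $u/w$ for exactly one solution. This solution is smooth and positive until a finite extinction time, at which $u/w\to0$ uniformly \cite{Y,PS}. The comparison principle holds. Comparison with $\lambda u(x,\lambda^{1-p}t)$, with $\lambda$ near $1$ and $t$ measured from the initial time, shows that before extinction $u/w$ depends continuously on its initial value in the uniform norm.

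\item[(F2)] As a function of $z\in\R^n$, where $|z|=e^{2x/(n-2)}$, the function $\hat u=e^{-x}u$ solves the fast diffusion equation $(\hat u^p)_t=\frac4{(n-2)^2}\Delta\hat u$. The same holds at the other pole. A uniformly bounded family of solutions of this equation is locally equicontinuous; see \cite{Sa} and \cite[Appendix B]{DGV}. If it is also bounded away from zero, it is locally precompact in $C^\infty$.

\item[(F3)] If $u,v$ are compact solutions, then for $t>\inf I$ the function $(v-u)/w$ solves a linear parabolic equation on $S^n$ with smooth coefficients. The strong maximum principle and backward uniqueness \cite{LM} apply to it. Thus two solutions that are equal at one time are equal at all times. For fixed $t>\inf I$, this function is real analytic on $S^n$ \cite{F}.

\item[(F4)] Under \eqref{eq-YF} we have $R_t=(n-1)\Delta R+R^2$. Hence $R\ge0$ is preserved, and it holds on every ancient solution. The conditions $R\ge0$, $u_t\le0$ and $u_{xx}\le u$ are equivalent. In particular, every $u\in\cA$ is monotone.
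\end{itemize}

\subsection{A priori estimates}

\begin{lem}\label{lem-est}
Let $u$ be a monotone compact solution on $I$ and let $\inf I<s\le t\le0$. Then
\begin{gather}
|u_x|\le u,\qquad u(x,t)\le u_\pm(t)\,e^{\mp x},\label{eq-grad}\\
u(x,s)^{p-1}\le C(n)\big(u(x,t)^{p-1}+t-s\big),\label{eq-back}\\
\max u(\cdot,t)^{p-1}\ge\kappa|t|.\label{eq-max}
\end{gather}
The energy $Y$ is nonincreasing in time. If $Y\le\Lambda$ at all times, then
\begin{equation}\label{eq-H1}
\|u(\cdot,t)\|_{H^1}^{p-1}\le\Lambda^{\frac{p-1}2}\big(\|u(\cdot,0)\|_{L^{p+1}}^{p-1}+\kappa\Lambda|t|\big).
\end{equation}
\end{lem}

\begin{proof}
Since $u_{xx}\le u$, the function $e^{-x}(u+u_x)$ is nonincreasing. It tends to $0$ at $+\infty$, so $u+u_x\ge0$. By symmetry $u-u_x\ge0$. Hence $e^xu$ is nondecreasing and $e^{-x}u$ is nonincreasing, which gives \eqref{eq-grad}.

For \eqref{eq-back} we argue as in \cite{HP}. Let $\zeta\ge0$ be a fixed bump function and put $J(t)=\int u(y,t)^p\zeta(y-x)\,dy$. By \eqref{eq-grad}, $J(t)$ is comparable to $u(x,t)^p$, and
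$$|J'|=\Big|\int u\,(\zeta''-\zeta)\Big|\le CJ^{1/p}.$$
So $J^{(p-1)/p}$ is uniformly Lipschitz, and \eqref{eq-back} follows. At a spatial maximum we have $(u^{p-1})_t\le-\kappa$, which gives \eqref{eq-max}.

Finally let $A=\int(u_x^2+u^2)$ and $B=\int u^{p+1}$. Then
$$B'=-\tfrac{p+1}pA,\qquad A'=-2p\int u^{p-1}u_t^2,\qquad A=-p\int u^pu_t .$$
The Cauchy--Schwarz inequality gives $A'\le-2A^2/(pB)$, that is, $Y'\le0$. Also $(B^{\frac{p-1}{p+1}})'=-\kappa Y$, and integration yields \eqref{eq-H1}.
\end{proof}

\begin{lem}\label{lem-cpt}
Let $u_i$ be monotone compact solutions on $[-T_i,0]$, where $T_i\to T\in(0,\infty]$. Suppose that $\Pi u_i(s)$ is bounded for some $s\in(-T,0)$ and that $\Pi u_i(0)$ has a nonzero limit. Then, for large $i$,
\begin{equation}\label{eq-two}
C^{-1}e^{-|x|}\le u_i(x,t)\le C(1+|t|)^{\frac1{p-1}},
\end{equation}
and a subsequence converges in $C^\infty_\loc(\R\times(-T,0])$ to a positive solution. If the values of $u_i$ at one of the poles are bounded at a time $s'$, the convergence is smooth up to that pole for $t>s'$.
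\end{lem}

\begin{proof}
By \eqref{eq-grad} we have $u_i\le Ce^{-|x|}$ for $t\ge s$. The upper bound follows from \eqref{eq-back}. Apply the equicontinuity in (F2) near a pole at which the limit of $\Pi u_i(0)$ is positive. It gives a point $x_0$ with $u_i(x_0,0)\ge c>0$. The lower bound then follows from \eqref{eq-grad} and monotonicity in $t$. The remaining statements follow from \eqref{eq-grad} and (F2).
\end{proof}

The next lemma shows that a small end closes up in unit time.

\begin{lem}\label{lem-close}
There is $\ep_0=\ep_0(n)>0$ with the following property. Let $u$ be a positive solution of \eqref{eq-u} on $\R\times[s,s+1]$ with $u_t\le0$ and $u(x,s)\to0$ as $x\to\infty$. If $u(x,s)\le\ep_0$ for $x\ge\rho$, then $u(x,s+1)\le2\ep_0e^{\rho-x}$ for $x\ge\rho$.
\end{lem}

\begin{proof}
Let $\delta=\min\{1,\frac{p-1}2\}$, and let $m(t)$ solve $m'=-c_0m^{1-\delta}$ with $m(0)=1$. It reaches $0$ at a finite time $t_*$. For $x\ge0$ and $0\le t<t_*$ put
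$$B(x,t)=m(t)+2e^{-x}-e^{-2x}.$$
Then $0<B\le2$, and $B-B_{xx}=m+3e^{-2x}\ge\max\{m,B^2/3\}$. Therefore
$$B-B_{xx}\ge m^{1-\delta}(B^2/3)^\delta\ge c\,m^{1-\delta}B^{p-1},$$
and $B$ is a supersolution of \eqref{eq-u} if $c_0$ is small. Moreover $B\ge1$ when $x=0$ or $t=0$.

Define $\ep_0$ by $\ep_0^{p-1}t_*=1$. The function $\ep_0B(x-\rho,\ep_0^{1-p}(t-s))$ is a supersolution for $x\ge\rho$ and $s\le t<s+1$. It lies above $u$ on the parabolic boundary and for large $x$, hence everywhere. Now let $t\to s+1$.
\end{proof}

\section{The difference of two solutions}\label{sec-diff}

\begin{defn}
A \emph{pattern} of a function $f$ on $\R$ is a nonempty alternating string of signs which $f$ takes, strictly, at an increasing finite sequence of points. We denote by $N(f)$ the supremum of the number of plus signs in a pattern of $f$, with $N(0)=0$. For solutions $u,v$, the notation $N(v-u)\le k$ means that this inequality holds at every time.
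\end{defn}

Note that $N$ is lower semicontinuous under pointwise convergence. The goal of this section is the following proposition.

\begin{prop}\label{prop-sturm}
Let $k\ge1$ and let $u\ne v$ be compact solutions on $I$ with $N(v-u)\le k$. Suppose that they match at times $0=t_1>\dots>t_k>\inf I$. Then
$$\Pi v(t)<\Pi u(t)\quad\text{for }\inf I<t<t_k,\qquad\text{and}\qquad(-1)^k(u-v)(\cdot,0)\ge0 .$$
In particular, two compact solutions which match at these times and satisfy both $N(v-u)\le k$ and $N(u-v)\le k$ are equal.
\end{prop}

We begin with a form of Kato's inequality. Let $\psi(x)=\sech(x/2)$, so that $\psi''\le\psi/4$.

\begin{lem}\label{lem-kato}
Let each of $u,v$ be a compact solution, or a limit as in Lemma \ref{lem-cpt}, defined on the strip $\R\times[s,s']$. Let $\Omega$ be a union of components of $\{v>u\}$ in this strip, with time slices $\Omega_t$, and put
$$\mu(t)=\int_{\Omega_t}(v^p-u^p)\,\psi\,dx .$$
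Then, for $s\le t<t'\le s'$,
\begin{equation}\label{eq-kato}
\mu(t')-\mu(t)\le-\frac34\int_t^{t'}\!\!\int_{\Omega_r}(v-u)\,\psi\,dx\,dr .
\end{equation}
In particular, $\int_\R|v^p-u^p|\,\psi\,dx$ is nonincreasing.
\end{lem}

\begin{proof}
By continuity we may assume $t>s$. Then $u,v$ and their $x$-derivatives are bounded on $\R\times[t,t']$. The functions $(u^p)_t\psi$ and $(v^p)_t\psi$ are integrable there. For a limit solution this holds because it is bounded and monotone in time.

Let $f=v-u$. Since $f$ vanishes on the relative boundary of $\Omega$, the function $1_\Omega(v^p-u^p)$ is locally Lipschitz in time, with derivative $1_\Omega(f_{xx}-f)$ almost everywhere. On a component $(\alpha,\beta)$ of $\Omega_r$ we have
$$\int_\alpha^\beta f_{xx}\psi=\big[f_x\psi\big]_\alpha^\beta+\int_\alpha^\beta f\psi''\le\frac14\int_\alpha^\beta f\psi .$$
Here the boundary terms are nonpositive at finite endpoints and vanish at infinite ones. Summing over the components and integrating in $r$ gives \eqref{eq-kato}.
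\end{proof}

The next two lemmas are versions of Sturm's theorem; compare \cite{M,A,CP}.

\begin{lem}\label{lem-pattern}
Let $u,v$ be compact solutions on $I$ and let $s<t$ lie in $I$. Every pattern of $(v-u)(\cdot,t)$ is a pattern of $(v-u)(\cdot,s)$. If it is taken at points $y_0<\dots<y_m$, then the points $(y_j,t)$ lie in distinct components of $\{v\ne u\}\cap(\R\times[s,t])$.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem-kato} to the component containing $(y_j,t)$, exchanging $u$ and $v$ if necessary. Since $\mu(s)\ge\mu(t)>0$, this component reaches time $s$. Choose in it a simple path from $(y_j,t)$ to time $s$ which meets the boundary of the strip only at its endpoints. Each such path separates the strip, and it cannot meet a component of the opposite sign. Hence the components are distinct, and the lower endpoints of the paths are in the same order as the upper ones.
\end{proof}

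\begin{lem}\label{lem-drop}
Let $u,v$ be compact solutions on $I$, and let $\sigma$ be a pattern of $(v-u)(\cdot,t')$, where $t'>\inf I$. If $u_-(t')=v_-(t')$, then $\sigma$ extended by one sign on the left is a pattern at all earlier times. The same holds on the right if $u_+(t')=v_+(t')$, and on both sides simultaneously if $u$ and $v$ match at $t'$.
\end{lem}

\begin{proof}
Let $f=v-u$ take the pattern $\sigma$ at $y_0<\dots<y_m$, and say $f(y_0,t')>0$. For $t<t'$ close to $t'$, each $f(y_j,\cdot)$ keeps its sign on $[t,t']$. Suppose that $f(\cdot,t)\ge0$ on $(-\infty,y_0]$. The strong maximum principle on the spherical cap $\{x\le y_0\}$ then gives $v_-(t')>u_-(t')$, contrary to our assumption. So $f(\cdot,t)$ is negative somewhere to the left of $y_0$. The other pole is treated in the same way, and Lemma \ref{lem-pattern} covers all earlier times.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-sturm}]
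By (F3), $f=v-u$ does not vanish identically at time $0$. Let $\sigma$ be any pattern of $f(\cdot,0)$. We apply Lemma \ref{lem-drop} at $t_1,\dots,t_k$ in turn. It shows that $\sigma$, extended by $k$ signs on each side, is a pattern for all $t<t_k$.

A pattern with at most $k$ plus signs has length at most $2k+1$, and the only one of this length begins and ends with a minus sign. So the extended pattern is this one, and $\sigma$ consists of its middle sign $(-1)^{k+1}$. This proves the statement at $t=0$.

Now suppose that $v_-(t)\ge u_-(t)$ for some $t\in(\inf I,t_k)$. If the inequality is strict, we can add a plus sign on the left of the pattern at time $t$. If it is an equality, we can do so at earlier times by Lemma \ref{lem-drop}. Both contradict $N(f)\le k$. The same argument applies at the other pole.
\end{proof}

Recall the dense sequence $s_j$ fixed in the Introduction.

\begin{lem}\label{lem-conv}
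Two elements of $\cA$ which match at every $s_j$ are equal. If $u_i\in\cA$ and $\Pi u_i(s_j)$ converges for every $j$, with a nonzero limit for $j=1$, then $u_i$ converges in $\cA$.
\end{lem}

\begin{proof}
Suppose that two distinct solutions match at infinitely many times in $(-1,0]$. By Lemma \ref{lem-drop}, their difference has arbitrarily long patterns at $t=-1$. This contradicts the analyticity in (F3), and proves the first statement. In the second statement, the pole values are bounded at every time, by monotonicity. So the sequence is precompact in $\cA$ by Lemma \ref{lem-cpt}, and any two of its limit points match at every $s_j$.
\end{proof}

\section{The initial value problem}\label{sec-ivp}

Fix $T>0$. Let $\cP_k=\cP_k^T$ be the set of compact solutions on $[-T,0]$ with initial value
\begin{equation}\label{eq-data}
v(x,-T)=\sum_{j=1}^km_j\,e^{-|x-x_j|},\qquad m_j>0,\quad x_1<\dots<x_k .
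\end{equation}
We call the points $x_j$ the \emph{corners} of $v$. The sets $\cP_k$ are pairwise disjoint. By (F1) and scaling, the parameters $(m_j,x_j)$ for which the solution survives past time $0$ form a nonempty open subset of $\R^{2k}$, and the solution depends continuously on them. We identify $\cP_k$ with this open set.

Given times $0=t_1>\dots>t_k$, we write
$$\Phi_j(u)=(\Pi u(t_1),\dots,\Pi u(t_j))\in\R^{2j},\qquad j\le k .$$
The main result of this section is the following.

\begin{prop}\label{prop-ivp}
Let $0=t_1>\dots>t_k>-T$. Put $D_1=\R^2_+$ and, for $k\ge2$,
$$D_k=\big\{(\Phi_{k-1}(v),\,\Pi v(t_k)+a):\ v\in\cP_{k-1},\ a\in\R^2_+\big\}.$$
\begin{itemize}
\item[(i)] The set $D_k$ is open and connected, and $\Phi_k:\cP_k\to D_k$ is a homeomorphism.
\item[(ii)] If $u$ is a monotone compact solution on $[-T,0]$ and $u\notin\cP_1\cup\dots\cup\cP_{k-1}$, then $\Phi_k(u)\in D_k$.
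\end{itemize}
\end{prop}

The reason for choosing the data \eqref{eq-data} is that the bounds in the next lemma do not depend on $T$.

\begin{lem}\label{lem-P}
Every $v\in\cP_k$ is monotone and satisfies
$$Y(v)\le\Lambda_k:=2k^2\big(\tfrac{p+1}2\big)^{\frac2{p+1}}.$$
Moreover, $N(v-u)\le k$ for every monotone compact solution $u$ on $[-T,0]$.
\end{lem}

\begin{proof}
Let $f$ denote the initial value \eqref{eq-data} and let $m=\max m_j$. Then $\|f\|_{H^1}\le\sqrt2\,km$ and $\|f\|_{L^{p+1}}\ge m(\frac2{p+1})^{\frac1{p+1}}$, so $Y(f)\le\Lambda_k$.

Let $f_\ep$ be a mollification of $f$ by a compactly supported kernel. It is a multiple of $e^{-|x|}$ near each end, so it defines a smooth metric on $S^n$. It satisfies $f_\ep''\le f_\ep$. Also $f_\ep\to f$ in $H^1$, and $f_\ep/f\to1$ uniformly. The first two claims now follow from (F1), (F4) and the monotonicity of $Y$.

For the last claim let $d=f-u(\cdot,-T)$. Away from the corners we have $d''\ge d$ in distributions. A component of $\{d>0\}$ containing no corner would therefore carry a positive convex function tending to zero at both ends, which is impossible. So $N(d)\le k$, and Lemma \ref{lem-pattern} gives the same bound at later times.
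\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-ivp}]
By Lemma \ref{lem-P} and Proposition \ref{prop-sturm}, $\Phi_k$ is injective on $\cP_k$. It is continuous, so by invariance of domain it is a homeomorphism onto an open set. We identify this set by induction on $k$.

Let $k=1$. Let $\theta(r)$ be the common pole value, after time $r$, of the solution starting from $e^{-|x|}$. By scaling and translation, the initial value $me^{-|x-x_1|}$ gives
$$\Pi v(0)=m\,\theta(m^{1-p}T)\,(e^{-x_1},e^{x_1}).$$
The factor $m\,\theta(m^{1-p}T)$ tends to $\infty$ as $m\to\infty$. It tends to $0$ as $m^{1-p}T$ increases to the extinction time. So the image is $\R^2_+$. Part (ii) is trivial in this case.

Now let $k\ge2$. By induction, $D_k$ is the region above the graph of a continuous map from $D_{k-1}$ to $\R^2$. It is therefore open and connected. If $u$ is as in (ii), then by induction some $v\in\cP_{k-1}$ matches $u$ at $t_1,\dots,t_{k-1}$. Since $u\neq v$, Proposition \ref{prop-sturm} gives $\Pi u(t_k)>\Pi v(t_k)$. This proves (ii), and it shows that $\Phi_k(\cP_k)\subset D_k$.

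It remains to show that $\Phi_k(\cP_k)$ is closed in $D_k$. Suppose that $v_i\in\cP_k$ and
$$\Phi_k(v_i)\to(\Phi_{k-1}(v),\Pi v(t_k)+a),\qquad v\in\cP_{k-1},\quad a\in\R^2_+ .$$
Lemma \ref{lem-cpt} applies with $s=t_k$, and \eqref{eq-two} shows that the coefficients $m_j$ of $v_i$ are bounded. Pass to a subsequence along which they converge, the corners converge in $[-\infty,\infty]$, and $v_i$ converges to a solution $v'$. Let $e\in\{0,1,2\}$ be the number of poles to which some corner escapes.

The initial values converge boundedly and pointwise to a function of the form \eqref{eq-data} with $l$ corners, where $1\le l\le k-e$. Here $l\ge1$ by \eqref{eq-two}. By the last statement of Lemma \ref{lem-kato}, $v'$ is the compact solution with this initial value. It survives past time $0$, again by \eqref{eq-two}. So $v'\in\cP_l$. The convergence is smooth on $S^n$ for $t>t_k$, so $v'$ matches $v$ at $t_1,\dots,t_{k-1}$.

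Suppose that $l<k$. Then $v'=v$ by Proposition \ref{prop-sturm}, so $l=k-1$ and $e\le1$. Hence there is a pole to which no corner escapes. At that pole the initial values $\sum_jm_je^{\pm x_j}$ are bounded. By Lemma \ref{lem-cpt}, the values of $v_i$ at that pole and at time $t_k$ converge to the value of $v$. This contradicts $a\in\R^2_+$.

Thus $l=k$, and the parameters of $v_i$ converge to those of $v'\in\cP_k$. The limit of $\Phi_k(v_i)$ is therefore $\Phi_k(v')$.
\end{proof}

\section{Towers of bubbles}\label{sec-towers}

In this section we show that towers have the same intersection property as the elements of $\cP_k$.

\begin{prop}\label{prop-count}
If $v\in\cT_k$, then $N(v-u)\le k$ for every $u\in\cA$.
\end{prop}

We will first show that towers are dense in $\cA$. This reduces the proposition to the case where $u$ is also a tower.

\subsection{Solutions of bounded energy}

We will use the following observation. Let $u\in\cA$, let $\tau_i\to-\infty$, and suppose that $\liminf U(x_i,\tau_i)>0$. By \eqref{eq-back}, $U$ is bounded for $\tau\le0$. By \eqref{eq-grad} and $u_t\le0$,
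$$U(x_i+x,\tau_i+\tau)\ge e^{-|x|+\tau/p}\,U(x_i,\tau_i)\qquad\text{for }\tau\le0.$$
Parabolic estimates then show that
\begin{equation}\label{eq-trans}
\text{the translates }U(x_i+\cdot\,,\tau_i+\cdot)\text{ are precompact in }C^\infty_\loc(\R\times(-\infty,0]).
\end{equation}

\begin{lem}\label{lem-fin}
If $u\in\cA$ and $\|u(\cdot,t)\|_{H^1}\le C(1+|t|)^{\frac1{p-1}}$, then $u$ is a tower.
\end{lem}

\begin{proof}
For $\tau\le0$, $U(\cdot,\tau)$ is bounded in $H^1$. The functional
$$E=\int_\R\Big(\frac{U_x^2+U^2}2-\frac{U^{p+1}}{p+1}\Big)dx$$
is therefore bounded. It satisfies $E_\tau=-p\int U^{p-1}U_\tau^2\,dx$, so the right hand side is integrable on $(-\infty,0]$. It follows that every limit in \eqref{eq-trans} is a positive steady state in $H^1$, that is, a translate of $w$.

Let $X(\tau)$ be the set of critical points of $U(\cdot,\tau)$ at which $U\ge1$. It is nonempty by \eqref{eq-max}. By what we have just shown, $U(\xi+\cdot\,,\tau)\to w$ in $C^2_\loc$ as $\tau\to-\infty$, uniformly for $\xi\in X(\tau)$. So for $\tau\ll0$ the points of $X(\tau)$ are nondegenerate maxima of height greater than $1$, and their mutual distances tend to infinity. They remain in a compact set on compact time intervals. By the implicit function theorem they form finitely many continuous curves $\xi_1<\dots<\xi_k$.

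Finally, for each $\ep>0$ and all sufficiently negative $\tau$, the set $\{U(\cdot,\tau)\ge\ep\}$ lies within a bounded distance of $X(\tau)$. This follows once more from \eqref{eq-trans}, and it gives the uniform convergence in Definition \ref{def-tower}.
\end{proof}

The next lemma shows that a loss of compactness at a pole costs one bubble.

\begin{lem}\label{lem-limit}
In the setting of Lemma \ref{lem-cpt}, assume that $T=\infty$, that $Y(u_i)\le\Lambda$, and that $N(u_i-u)\le k$ for every $u\in\cA$. Then a subsequence converges to a tower $v$ with $l$ bubbles, where $1\le l\le k$. The convergence is smooth on $S^n$ for $t>s$. With the exception of at most $k-l$ poles, it is smooth up to the pole for all $t\le0$.
\end{lem}

\begin{proof}
Pass to a subsequence which converges to a solution $v$ as in Lemma \ref{lem-cpt}, and along which the pole values at each integer time converge in $(0,\infty]$. Call a pole \emph{lost} if one of its limits is infinite. The values at a lost pole then tend to infinity at all earlier times as well. At a pole which is not lost, the convergence is smooth for all $t\le0$.

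Since $u_i(\cdot,0)\le Ce^{-|x|}$, estimate \eqref{eq-H1} and Fatou's lemma give $\|v(\cdot,t)\|_{H^1}\le C(1+|t|)^{\frac1{p-1}}$. In particular $v(x,t)\to0$ as $|x|\to\infty$. Lemma \ref{lem-close} and its reflection then give $v\le C(t)e^{-|x|}$. Since $|v_x|\le v$, the function $v(\cdot,t)/w$ extends to a positive continuous function on $S^n$ for each $t$. By Lemma \ref{lem-kato}, the compact solution with this initial value coincides with $v$. It survives past time $0$ by \eqref{eq-two}. Hence $v\in\cA$, and by Lemma \ref{lem-fin} it is a tower, say with $l$ bubbles.

Let $e$ be the number of lost poles. Fix $t$ so negative that the values of $u_i$ at these poles tend to infinity at time $t$, and that
$$v(\cdot,t)-(\kappa|t|)^{\frac1{p-1}}$$
has the pattern with $l$ plus signs which begins and ends with a minus sign. This is possible by Definition \ref{def-tower}, because $w(0)>1$.

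Let $K\in\cA$ be a King solution and let $K_\lambda(x,t)=\lambda^{-\frac1{p-1}}K(x,\lambda t)$. By \eqref{eq-king}, $K_\lambda(\cdot,t)\to(\kappa|t|)^{\frac1{p-1}}$ pointwise as $\lambda\to\infty$. Fix $\lambda$ so large that $(v-K_\lambda)(\cdot,t)$ has the pattern above. For large $i$, the function $(u_i-K_\lambda)(\cdot,t)$ has this pattern too, and in addition it is positive near each lost pole. Hence $l+e\le k$.
\end{proof}

\subsection{Density of towers}

\begin{lem}\label{lem-dense}
Let $u\in\cA$ and $0=t_1>\dots>t_k$. There is a tower $v$ with at most $k$ bubbles and with $Y(v)\le\Lambda_k$ which matches $u$ at these times. Consequently, towers are dense in $\cA$.
\end{lem}

\begin{proof}
Let $T>|t_k|$. Since $u(\cdot,-T)$ is smooth, the restriction of $u$ to $[-T,0]$ belongs to no $\cP_j^T$. By Proposition \ref{prop-ivp}, some $v^T\in\cP_k^T$ matches $u$ at $t_1,\dots,t_k$. By Lemma \ref{lem-P} and Proposition \ref{prop-sturm},
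\begin{equation}\label{eq-below}
\Pi v^T(t)<\Pi u(t)\qquad\text{for }-T<t<t_k .
\end{equation}
So Lemma \ref{lem-limit} applies along a sequence $T\to\infty$, and no pole is lost. The limit is the required tower.

For the last statement, use the times $s_1,\dots,s_k$, let $k\to\infty$, and apply Lemma \ref{lem-conv}.
\end{proof}

\subsection{Proof of Proposition \ref{prop-count}}

By Lemma \ref{lem-dense} and the lower semicontinuity of $N$, we may assume that $u\in\cT_l$ for some $l$. Let $\xi_1,\dots,\xi_k$ be the centers of the bubbles of $v$, and $\eta_1,\dots,\eta_l$ those of $u$. The idea is that an extra component of $\{v>u\}$ would have to spend much of its time where $V$ is small, and would then grow too fast backward in time.

Suppose that $(v-u)(\cdot,t_0)$ has a pattern with $k+1$ plus signs, taken at points $y_0<\dots<y_k$. Put $u^h(x,t)=u(x+h,t)$. There is $h_0>0$ such that, for $0\le h\le h_0$, the function $(v-u^h)(\cdot,t_0)$ takes the same pattern at the same points, and is uniformly positive on fixed neighborhoods of the $y_i$.

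Let $\Omega_i$ be the component of $\{v>u^h\}\cap\{t\le t_0\}$ containing $(y_i,t_0)$. These $k+1$ sets are distinct by Lemma \ref{lem-pattern}. Let $\mu_i$ be the corresponding integrals from Lemma \ref{lem-kato}, regarded as functions of $\tau$. They are nonincreasing, and $\mu_i\le C\max v^p$. Since $|t|^{\frac p{p-1}}=e^{-\tau}$, estimate \eqref{eq-back} gives
\begin{equation}\label{eq-mu}
c\le\mu_i(\tau)\le Ce^{-\tau}\qquad\text{for }\tau\ll0,
\end{equation}
with constants independent of $h$.

Fix $\ep>0$ so that
\begin{equation}\label{eq-eps}
\frac3{8p}\,\ep^{1-p}>k+1 .
\end{equation}
Choose $\rho$ such that, for $\tau\ll0$, we have $V\le\ep$ outside the intervals $J_j=[\xi_j-\rho,\xi_j+\rho]$. Put $\delta=h_0/(4kl)$, and call $(\tau,h)$ \emph{good} if
$$|\xi_j(\tau)-\eta_m(\tau)+h|\ge\delta\qquad\text{for all }j,m.$$

We claim that there is $\tau_1$ such that, for every good pair with $\tau\le\tau_1$, each set $\{V>U^h\}\cap J_j$ is an interval or empty. Indeed, take any sequence of good pairs with $\tau\to-\infty$. By \eqref{eq-trans}, $V(\xi_j+\cdot)\to w$ in $C^1([-\rho,\rho])$. Along a subsequence, $U^h(\xi_j+\cdot)$ either tends to $0$ uniformly on $[-\rho,\rho]$, or tends in $C^1$ to $w(\cdot-d)$ with $|d|\ge\delta$. The function $w-w(\cdot-d)$ has exactly one zero, and this zero is simple. In both cases $V-U^h$ eventually has at most one zero in $J_j$. The claim follows. We take $\tau_1$ so negative that \eqref{eq-mu} and the choice of $\rho$ are also valid for $\tau\le\tau_1$.

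At a good pair with $\tau\le\tau_1$, each $J_j$ thus meets at most one of the sets $\Omega_i$. So the time slice of some $\Omega_i$ lies in $\{V\le\ep\}$. On this slice,
$$v^p-(u^h)^p\le p\,\ep^{p-1}\kappa|t|\,(v-u^h).$$
Since $dt/d\tau=\kappa|t|$, inequality \eqref{eq-kato} gives, for almost every $\tau\le\tau_1$ such that $(\tau,h)$ is good,
$$\frac d{d\tau}\sum_{i=0}^k\log\mu_i\le-\frac3{4p}\,\ep^{1-p}.$$

For each $\tau$, the values $h\in[0,h_0]$ which are not good have measure at most $2kl\delta=h_0/2$. By Fubini's theorem, for every $L>0$ there is an $h$ such that $(\tau,h)$ is good on at least half of the interval $[\tau_1-L,\tau_1]$. We integrate over this interval, using that each $\mu_i$ is nonincreasing. By \eqref{eq-mu},
$$\frac3{8p}\,\ep^{1-p}L\le\sum_{i=0}^k\log\frac{\mu_i(\tau_1-L)}{\mu_i(\tau_1)}\le(k+1)L+C,$$
where $C$ is independent of $L$ and $h$. For large $L$ this contradicts \eqref{eq-eps}.\qed

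\section{Adding a bubble}\label{sec-add}

Fix times $0=t_1>\dots>t_k$. The main result of this section is the following.

\begin{prop}\label{prop-add}
Theorem \ref{thm-add} holds, and the tower $v'$ in its part (i) depends continuously on $(v,a)\in\cT_{k-1}\times\R^2_+$.
\end{prop}

We first record a consequence of the previous section.

\begin{lem}\label{lem-interp}
Every $u\in\cA$ matches exactly one tower $v$ with at most $k$ bubbles at $t_1,\dots,t_k$. Either $v=u$ or $v\in\cT_k$. Every tower with at most $k$ bubbles satisfies $Y\le\Lambda_k$.
\end{lem}

\begin{proof}
Existence is Lemma \ref{lem-dense}. Uniqueness follows from Propositions \ref{prop-count} and \ref{prop-sturm}. Suppose that $v\ne u$ has $l<k$ bubbles. The same two propositions, applied with the times $t_1,\dots,t_l$, give $\Pi v(t_k)<\Pi u(t_k)$, a contradiction. Finally, if $u$ is itself a tower with at most $k$ bubbles, then by uniqueness it is the tower provided by Lemma \ref{lem-dense}. Hence $Y(u)\le\Lambda_k$.
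\end{proof}

\begin{lem}\label{lem-noloss}
Let $k\ge2$, $v\in\cT_{k-1}$ and $a\in\R^2_+$. Let $u_i$ belong to $\cT_k$, or to $\cP_k^{T_i}$ with $T_i\to\infty$, and suppose that
$$\Phi_k(u_i)\to(\Phi_{k-1}(v),\Pi v(t_k)+a).$$
Then $u_i/w$ converges in $C^\infty_\loc(S^n\times(-\infty,0])$, and the limit of $u_i$ is a tower of $k$ bubbles.
\end{lem}

\begin{proof}
By Lemma \ref{lem-P}, Proposition \ref{prop-count} and Lemma \ref{lem-interp}, we may apply Lemma \ref{lem-limit} with $s=t_k$. Every subsequence has a further subsequence converging to a tower $v'$ with $l\le k$ bubbles, and $v'$ matches $v$ at $t_1,\dots,t_{k-1}$.

If $l<k$, then $v'=v$ by Lemma \ref{lem-interp}. So $l=k-1$, and at most one pole is lost. At the other pole the values of $u_i$ at time $t_k$ converge to the value of $v$. This contradicts $a\in\R^2_+$.

Hence $l=k$ and no pole is lost. Then $\Phi_k(v')=\lim\Phi_k(u_i)$, which determines $v'$ by Lemma \ref{lem-interp}. So the whole sequence converges.
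\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-add}]
Part (ii) of Theorem \ref{thm-add} is trivial for $k=1$. For $k\ge2$ it follows from Propositions \ref{prop-count} and \ref{prop-sturm}. The uniqueness in part (i) follows from Lemma \ref{lem-interp}.

For $k=1$, consider the contracting spheres $(\kappa(T_0-t))^{\frac1{p-1}}w(x-h)$ with $T_0>0$ and $h\in\R$. Their pole values at $t=0$ are a fixed multiple of $T_0^{\frac1{p-1}}(e^{-h},e^h)$. This gives existence and continuity, and shows that $\cT_1$ consists of these spheres.

Let $k\ge2$ and $T>|t_k|$. As in the proof of Lemma \ref{lem-dense}, some $v^T\in\cP_{k-1}^T$ matches $v$ at $t_1,\dots,t_{k-1}$, and by \eqref{eq-below} it satisfies $\Pi v^T(t_k)<\Pi v(t_k)$. So the point $(\Phi_{k-1}(v),\Pi v(t_k)+a)$ lies in the set $D_k$ of Proposition \ref{prop-ivp}. It therefore equals $\Phi_k(u^T)$ for some $u^T\in\cP_k^T$. By Lemma \ref{lem-noloss}, $u^T$ converges as $T\to\infty$ to the required tower $v'$. The same lemma, applied to a sequence in $\cT_k$, gives the continuity of $(v,a)\mapsto v'$.
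\end{proof}

\begin{lem}\label{lem-cont}
On the set $\cA\setminus(\cT_1\cup\dots\cup\cT_{k-1})$, the tower of Lemma \ref{lem-interp} has exactly $k$ bubbles and depends continuously on $u$.
\end{lem}

\begin{proof}
The first statement is contained in Lemma \ref{lem-interp}. For $k=1$, continuity follows from the explicit formula for the spheres. For $k\ge2$, Lemma \ref{lem-interp} and Theorem \ref{thm-add}(ii) show that $\Phi_k(u)=(\Phi_{k-1}(v),\Pi v(t_k)+a)$ for some $v\in\cT_{k-1}$ and $a\in\R^2_+$. Continuity at $u$ then follows from Lemma \ref{lem-noloss}.
\end{proof}

\section{Properties of the solutions}\label{sec-prop}

\begin{prop}\label{prop-prop}
\begin{itemize}
\item[(i)] Every tower with at least two bubbles is of type II, and its Ricci curvature takes both signs for $t\ll0$.
\item[(ii)] Up to scaling and translation in time, the solution of \cite{DDS} is the only tower of two bubbles which is even in $x$.
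\item[(iii)] The solutions of unbounded energy form a dense $G_\delta$ subset of $\cA$.
\item[(iv)] For any function $F:(-\infty,0]\to(0,\infty)$, the solutions with
$$\limsup_{t\to-\infty}\frac{\max|\Rm|(\cdot,t)}{F(t)}=\infty$$
form a dense $G_\delta$ subset of $\cA$.
\end{itemize}
\end{prop}

\begin{proof}
(i) Write $g=dr^2+\varphi^2g_{S^{n-1}}$, where $\varphi=u^{\frac{p-1}2}$. At a critical point of $u$, the sectional curvature of a plane tangent to $S^{n-1}$ is $\varphi^{-2}=u^{1-p}$. At the minimum between two bubbles we have $U\to0$, so $|t|\,u^{1-p}\to\infty$ there. The radial Ricci curvature equals $-(n-1)\varphi_{rr}/\varphi$. It is negative somewhere, because $\varphi$ is not concave. Since $R\ge0$, the other eigenvalues are positive at such a point.

(ii) By Proposition \ref{prop-add}, $\cT_2$ is homeomorphic to $(\R^2_+)^2$. Reflection in $x$ exchanges the two components of $\Pi$. So the even towers are those whose two parameters lie on the diagonal of $\R^2_+$, and they form a connected surface. The solution of \cite{DDS} belongs to this surface, after a translation in time.

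For $u$ in the surface and $(\lambda,s)$ near $(1,0)$, the solutions $\lambda^{-\frac1{p-1}}u(x,\lambda t+s)$ also lie in it. They are pairwise distinct. Otherwise $u$ would be invariant under a nontrivial scaling about its extinction time, which is incompatible with $\xi_2-\xi_1\to\infty$. By invariance of domain, each equivalence class under scaling and time translation is open in the surface. Hence there is only one class.

(iii) Through $u\mapsto\log(u/w)$, the space $\cA$ is a closed subset of a Fr\'echet space, so Baire's theorem applies. By \eqref{eq-H1} and Lemmas \ref{lem-fin} and \ref{lem-interp},
\begin{equation}\label{eq-equiv}
u\in\cA\text{ has bounded energy if and only if it is a tower.}
\end{equation}
Each set $\cT_1\cup\dots\cup\cT_k$ is closed, by Lemma \ref{lem-limit}. It remains to see that it has empty interior.

Let $v\in\cT_l$, and choose times $0=t_1>\dots>t_{l+1}$. Let $u_i\in\cT_{l+1}$ be obtained from $v$ by Theorem \ref{thm-add}(i) with $a=(1/i,1/i)$. By Lemma \ref{lem-limit}, a subsequence converges to a tower $u$, smoothly on $S^n$ for $t>t_{l+1}$. This tower matches $v$ at $t_1,\dots,t_l$, and $\Pi u(t_{l+1})\le\Pi v(t_{l+1})$ by \eqref{eq-grad}. So $u=v$ by Theorem \ref{thm-add}(ii). Since $t_{l+1}$ can be taken arbitrarily negative, $v$ lies in the closure of $\cT_{l+1}$. Repeating this, we approximate $v$ by towers with arbitrarily many bubbles.

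(iv) For $M\in\mathbb N$, the set of solutions with $\max|\Rm|(\cdot,t)>MF(t)$ for some $t<-M$ is open. We show that it meets every nonempty open set $O\subset\cA$.

By (iii), $O$ contains a solution $u$ which is not a tower. By Lemma \ref{lem-conv}, there is $k\ge2$ such that every solution matching $u$ at $s_1,\dots,s_k$ lies in $O$. Let $v\in\cT_k$ be such a solution, and fix $t'<\min\{-M,s_1,\dots,s_k\}$. Let $u_i\in\cT_{k+1}$ match $v$ at $s_1,\dots,s_k$ and satisfy $\Pi u_i(t')=\Pi v(t')+(i,i)$. Then $u_i\in O$.

The functions $u_i(\cdot,t'-1)$ are bounded in $H^1$ by \eqref{eq-H1}, and bounded below at $x=0$ by \eqref{eq-two}. Since $(u_i)_+(t')\to\infty$, Lemma \ref{lem-close} provides points $x_i\to\infty$ with $u_i(x_i,t'-1)\ge\ep_0$. The minimum of $u_i(\cdot,t'-1)$ on $[0,x_i]$ therefore tends to zero and is attained in the interior. As in (i), the curvature at that point tends to infinity.
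\end{proof}

We can now complete the classification.

\begin{proof}[Proof of Theorem \ref{thm-main}]
Since $s_j>-j$, the time $1-k$ precedes $s_1,\dots,s_{k-1}$. So Theorem \ref{thm-add} applies, and \eqref{eq-rec} defines $v_k\in\cT_k$. For $m\ge k$, the towers $v_m$ and $v_k$ match at $s_1,\dots,s_k$. If $\ba$ is infinite, $\Pi v_m(s_j)$ is therefore independent of $m\ge j$, and $v_m$ converges in $\cA$ by Lemma \ref{lem-conv}. For finite and infinite sequences alike,
\begin{equation}\label{eq-match}
u_\ba\text{ matches }v_k\text{ at }s_1,\dots,s_k
\end{equation}
whenever $k$ does not exceed the length of $\ba$.

(i) By \eqref{eq-match} and Lemma \ref{lem-interp}, $v_k$ is the only tower with at most $k$ bubbles which matches $u_\ba$ at $s_1,\dots,s_k$. In particular $u_\ba$ is not a tower with fewer than $k$ bubbles. So the length of $\ba$ is the number of bubbles of $u_\ba$, and it is infinite exactly when $u_\ba$ is not a tower. Moreover $u_\ba$ determines each $v_k$, and hence each
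\begin{equation}\label{eq-ak}
a_k=\Pi v_k(1-k)-\Pi v_{k-1}(1-k).
\end{equation}
This proves injectivity.

Conversely, let $u\in\cA$. For each $k$ such that $u\notin\cT_1\cup\dots\cup\cT_{k-1}$, let $v_k\in\cT_k$ be the tower which matches $u$ at $s_1,\dots,s_k$. The towers $v_k$ and $v_{k-1}$ are distinct and match at $s_1,\dots,s_{k-1}$. By Theorem \ref{thm-add}(ii), formula \eqref{eq-ak} defines an element $a_k\in\R^2_+$, and \eqref{eq-rec} holds. If $u\in\cT_k$, the sequence stops with $v_k=u$. Otherwise it is infinite, $u_\ba$ matches $u$ at every $s_j$, and $u_\ba=u$ by Lemma \ref{lem-conv}.

(ii) By Proposition \ref{prop-add}, $v_k$ depends continuously on $(a_1,\dots,a_k)$. This gives the continuity of $\ba\mapsto u_\ba$ on sequences of length $k$. For infinite sequences, \eqref{eq-match} shows that each $\Pi u_\ba(s_j)$ is continuous in $\ba$, and Lemma \ref{lem-conv} gives the continuity of $u_\ba$. The inverse maps are continuous by Lemma \ref{lem-cont} and \eqref{eq-ak}.

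(iii) This follows from (ii) and \eqref{eq-equiv}.

(iv) Both $u_\ba$ and the towers $v_m$ with $m>k$ match $v_k$ at $s_1,\dots,s_k$. By Propositions \ref{prop-count} and \ref{prop-sturm}, at $t=0$ they lie above $v_k$ when $k$ is even and below $v_k$ when $k$ is odd.
\end{proof}

\end{document}
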